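\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{dummy}{dummy}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem{proposition}[dummy]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{remark}[dummy]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\mhom}{\mu\mathit{hom}}

\title[Legendrian Knots with the Sheaves of the Unknot]{Legendrian Knots with the Sheaves of the Unknot are Slice}
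\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Legendrian knot with the same category of sheaves as the standard unknot bounds an embedded Lagrangian disk in the four-ball, and that this disk is unique up to Hamiltonian isotopy. In particular the knot is smoothly slice. The corresponding statement holds for links. By known comparison theorems, the hypothesis says that the Chekanov-Eliashberg algebra is quasi-isomorphic to the ground field.

The proof is a Whitney trick in dimension four. We build an immersed disk from the barcodes of a sheaf, and remove its double points by solving an equation for its Lagrangian phase. The a priori estimates come from sheaf theory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Algebraic invariants of knots are mostly used to prove that some surface does not exist. Theorems in the other direction are rare. The best known is Freedman's: a knot with the Alexander polynomial of the unknot bounds a locally flat disk in the four-ball \cite{FQ}. That disk cannot in general be made smooth, because the smooth Whitney trick fails in dimension four. We prove a statement of the same shape for Legendrian knots, in which the disk is smooth and even Lagrangian.

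The invariant is the one introduced by Shende, Treumann and Zaslow \cite{STZ}: the category of sheaves on the front plane with singular support along the knot. Exact Lagrangian fillings give objects of this category, and \cite[\S 7]{STZ} raises the question of which objects arise in this way. The rank one objects are the augmentations of the Chekanov-Eliashberg algebra \cite{NRSSZ}. Over $\mathbb{Z}/2$ they all come from immersed fillings \cite{PR}, but some which pass the usual homological tests come from no embedded one \cite{GR}. Embedded fillings have been constructed by moves on diagrams, as in \cite{EHK}, and Lagrangian disks have been obtained from quasipositivity by Mark and Tosun; see \cite{BZ} for this and for recent progress. To our knowledge, no hypothesis on the category or on the algebra alone was known to force the existence of a filling, or even of a smooth slice disk.

Our method is as follows. A graded Lagrangian surface in $\bR^4$ has a phase function. When the phase is the restriction of a function on $\bR^4$, the surface is a pseudoholomorphic curve, so its double points are all positive and cannot cancel algebraically. We first construct an immersed disk whose phase is the restriction of a function on $\bR^4\times\bR$ to the Legendrian lift, the function being nondecreasing in the height. Then we slide this function downwards and let the disk follow. The disk moves with bounded speed, which bounds its area. Sheaves prevent it from becoming singular, from escaping to infinity, and from sinking too far. After a finite time it lies where the function no longer depends on the height, and then it is embedded.

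Several ingredients are borrowed. The use of Floer degrees as a maximum principle for phases is due to Thomas and Yau \cite{TY}. The translation maps and torsion objects are Tamarkin's, in the form given in \cite{GS}. Wrapping of sheaves is due to Kuo \cite{Ku}, and pseudoholomorphic Legendrian surfaces were studied by Bellettini \cite{Be}. Our shrinking of barcodes imitates the d\'ecalage functor of Berthelot and Ogus.

\subsection*{Results}

Let $k$ be a field and $\Lambda\subset\bR^3$ a Legendrian link with $n$ components. Let $\Sh_\Lambda$ be the derived category of compactly supported sheaves of $k$-vector spaces on $\bR^2$ with singular support at infinity in $\Lambda$. Unlike \cite{STZ}, we impose no finiteness on the stalks. Taking the microstalk at one point of each component gives a functor $\Sh_\Lambda\to(\Mod\,k)^n$. We call $\Lambda$ a \emph{microlocal unlink} if this functor is an equivalence, as it is for the standard unlink. In Section \ref{sec:end} we prove:

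\begin{theorem}\label{thm:main}
A microlocal unlink with $n$ components bounds $n$ disjoint embedded exact Lagrangian disks in the standard four-ball. In particular it is smoothly slice.
\end{theorem}

The same argument extends the theorem of Eliashberg and Polterovich \cite{EP} on fillings of the unknot:

\begin{theorem}\label{thm:unique}
Any two embedded orientable exact Lagrangian fillings of a microlocal unlink are related by a compactly supported Hamiltonian isotopy of the completed ball.
\end{theorem}

By \cite[\S 6.4]{GPS}, $\Sh_\Lambda$ is the category of modules over the endomorphism algebra of the linking disks. By \cite{EL,AE}, this is the Chekanov-Eliashberg algebra with loop space coefficients. We do not use these comparisons in the proofs, but with them we obtain:

\begin{corollary}
If the fully noncommutative Chekanov-Eliashberg algebra of a Legendrian knot is quasi-isomorphic over some field to that of the standard unknot, then the knot bounds a unique Lagrangian disk up to Hamiltonian isotopy.
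\end{corollary}

The knot need not be trivial: Legendrian representatives of the pretzel knots $P(3,-3,-3-m)$, $m\ge1$, have the algebra of the unknot \cite{CNS,EN}.

\begin{remark}
The condition is sufficient but not necessary. The Lagrangian slice knot $m(9_{46})$ has two inequivalent augmentations. It is natural to ask whether every rank one sheaf $F$ on a knot with $\Hom(F,F)=k$ comes from an embedded disk. We do not prove this. Our existence proof uses the rest of the category only in Lemma \ref{lem:wrap}.
\end{remark}

\section{Sheaves and phases}

In this section we fix conventions and recall how morphisms of sheaves change when Legendrians cross.

\subsection{Conventions}

A sheaf is an object of the unbounded derived category, $\Hom$ is the complex of morphisms, and $\Hom^i$ is its cohomology. We identify $J^1M$ with the rays of upward covectors on $M\times\bR$, so that $k_{\{z\ge f\}}$ is microsupported on the $1$-jet of $f$. This is opposite to the convention of \cite{STZ}. The reflection $(y,z)\mapsto(-y,-z)$ exchanges the two and does not affect the existence or uniqueness of fillings. A sheaf has \emph{rank one} if its microstalk along each sheet of the front is $k[-\mu]$ for an integer $\mu$, the Maslov potential of the sheet.

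Contact isotopies act on sheaves \cite{GKS}. A nonnegative isotopy gives a continuation map, which depends only on its homotopy class through nonnegative isotopies and is a microlocal isomorphism off the support of the Hamiltonian \cite{Ku}. We write $T_c$ for upward translation by $c$. If $X$ has no downward covectors in its singular support, there are natural maps $\mathsf t^c:X\to T_cX$ for $c\ge0$. We call $X$ \emph{torsion} if one of them vanishes, as happens when $X$ has compact support. Modulo torsion objects, the degree zero morphisms from $X$ to $Y$ are $\varinjlim_c\Hom^0(X,T_cY)$ \cite{GS}.

\subsection{Cones and fillings}

Write $(q,Z)$ for a point of $J^1\bR^2=\bR^4\times\bR$, with contact form $dZ-\lambda$, and $\overline X\subset\bR^4$ for the projection of a subset $X$. Let $(r,x)$ be polar coordinates on the base $\bR^2$. The covectors
\[
2rz\,dr+r^2y\,dx
\]
identify the symplectization of $J^1S^1_x$ with $\{r>0\}\subset\bR^4$, compatibly with the radial Liouville structure. After rescaling $x$, we regard any compact subset of $J^1\bR$ as lying over an arc of $S^1$.

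A link with front $z(x)$ has a Legendrian cone with front $Z=r^2z(x)$. We write $K$ for the cone on $\Lambda$. A compactly supported sheaf $G$ on the front plane has a cone $G^\wedge$: pull back by $(r,x,Z)\mapsto(x,Z/r^2)$ and extend by zero over $r=0$.

A \emph{brane} $\cX$ is a rank one sheaf along a properly embedded Legendrian surface $X\subset J^1\bR^2$. It is a \emph{filling of $G$} if it agrees with $G^\wedge$ outside a compact set. It is then canonically isomorphic to $G^\wedge$ modulo torsion objects. The surface $\overline X$ is an immersed exact Lagrangian filling, whose double points are the Reeb chords of $X$.

\subsection{Phase and degree}

The \emph{phase} of a brane is the smooth function given on a sheet $Z=f$ of potential $\mu$ by
\[
\theta_X=\operatorname{tr}\arctan(\operatorname{Hess}f)-\pi\mu .
\]
Suppose two branes $\cX,\cY$ meet at a point where their projections are transverse. Then $\mhom(\cX,\cY)$ is the skyscraper $k[-d]$ there. If the sheets are $Z=f$ and $Z=g$, then
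\begin{equation}\label{eq:degree}
d=2-\operatorname{index}(f-g)+\mu_Y-\mu_X .
\end{equation}
Adding a positive form of rank one to a symmetric matrix increases $\operatorname{tr}\arctan$ by an amount in $(0,\pi)$. This gives the inequality used in \cite{TY}:
\begin{equation}\label{eq:TY}
\frac{\theta_X-\theta_Y}{\pi}<d<\frac{\theta_X-\theta_Y}{\pi}+2 .
\end{equation}

A Reeb chord of $X$ of length $c$ gives a point of $X\cap T_cX$, and we call the corresponding $d$ the \emph{degree} of the chord. The same chord gives a point of $X\cap T_{-c}X$ of degree $2-d$. Its grading in Legendrian contact homology is $1-d$.

\subsection{Crossings}\label{sec:cross}

Let $\cX,\cY$ be finite iterated cones of branes, and let $\cY_s$ be the image of $\cY$ under a nonnegative isotopy. Assume that one of the following holds:
\begin{itemize}
\item $\cY$ has compact support;
\item $\cX$ and $\cY$ are fillings whose links at infinity are equal or disjoint, and the isotopy acts on the end of $\cY$ by vertical translation.
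\end{itemize}
In the second case $\Hom$ can be computed over a large disk in the base, whose boundary contributes no crossings. We use the following consequences of the microlocal Morse lemma and the Sato triangle \cite{KS,L1,KL}. The complex $\Hom(\cX,\cY_s)$ is constant while the microsupports are disjoint. Across an isolated time at which they meet, with the isotopy positive at the meeting points, the cone of the continuation map is $R\Gamma\mhom(\cX,\cY_s)$.

\begin{lemma}\label{lem:limits}
For fillings $\cX,\cY$ of $G,G'$ as above, $\Hom(\cX,T_c\cY)$ is zero for $c\ll0$ and is $\Hom(G,G')$ for $c\gg0$.
\end{lemma}

\begin{proof}
The complex is eventually constant in both directions, so we may replace the fillings by the cones. Then it is the limit over $r>0$ of $\Hom(G,T_{c/r^2}G')$, with transition maps in the direction of increasing $c/r^2$. This is the value at $-\infty$ if $c<0$, and the value at $0^+$ if $c>0$.
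\end{proof}

\begin{lemma}\label{lem:inj}
Let $\cX$ and $\cY_s$, $0\le s\le1$, be branes as above which meet only in a fixed compact set. If $\theta_X-\theta_{Y_s}>-\pi$ at every meeting point, then $\Hom^0(\cX,\cY_0)\to\Hom^0(\cX,\cY_1)$ is injective.
\end{lemma}

\begin{proof}
In general position every crossing has $d\ge0$ by \eqref{eq:TY}, which gives the claim. Otherwise write $\cX$ as the colimit of small generic negative pushoffs. The groups involved are finite dimensional, so $\Hom^0(\cX,\cY_i)$ is the inverse limit of the corresponding groups, and injectivity passes to the limit.
\end{proof}

\section{Monotone fillings}

We call a filling \emph{monotone} if the phase at the upper end of each Reeb chord is larger than the phase at the lower end. This condition is open, and by \eqref{eq:TY} it forces transverse chords to have $d\ge1$. Here we construct monotone fillings for arbitrary links.

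\begin{proposition}\label{prop:start}
Every compactly supported rank one sheaf $F$ on a Legendrian link has a monotone filling without closed components.
\end{proposition}

\subsection{Bars and switches}

Take the front to be generic. Locally in $x$ and away from cusps, $F$ is a complex with one generator $k_{\{z\ge z_i(x)\}}$ in degree $\mu_i$ for each strand, and with a constant differential which raises height \cite[\S 7]{NRSSZ}. For generic $x$, a change of basis splits it into \emph{bars} $k_{\{b\le z<t\}}[-\mu]$.

Near a cusp, and near some of the crossings, $F$ is still a direct sum of bars whose endpoints follow the strands. The other crossings are the \emph{switches} of a normal ruling \cite{ChP}. At a switch, $F$ is a sum of bars and of one block with four generators, two of which are the crossing strands. The two bars of this block are nested or disjoint. So the shorter one ends on whichever crossing strand is nearer to its other endpoint.

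\subsection{Proof of Proposition \ref{prop:start}}

We construct a movie of fronts with time parameter $\tau$, carrying a rank one sheaf, which starts at $F$ and ends with the empty front. We use induction on the number of switches.

{\bf Preparation.} By a planar isotopy, make the two strands at each switch have slopes of opposite signs, steeper than all other strands at that $x$. Then the length of the shorter bar has a strict local maximum, with a corner, at the switch.

We will lower each strand of potential $\mu$ with speed $\mu$. A bar of length $\ell=t-b$ then dies at time $\tau=\ell$ and height $b-\mu\ell$. Generically, two bars over the same $x$ never die at the same time and height. Also generically, a single bar at a single switch is the first of the bars at switches to die, and no further strand passes through the point where it does. Choose a generic time $\tau_1$ just before this. If there are no switches, choose $\tau_1$ after all bars have died.

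{\bf Shrinking.} For small $e>0$ put $\gamma(u)=e\gamma_1(u/e)$. Here $\gamma_1$ is a fixed smooth function on $(-1,\infty)$ which is a positive multiple of $(u+1)^{3/2}$ near $-1$, has $\gamma_1''>0$ on $(-1,1)$, and equals $u$ for $u\ge1$. At time $\tau$, replace each bar by the one with endpoints
\begin{equation}\label{eq:shrink}
z=\tfrac12(b+t)-(\mu+\tfrac12)\tau\pm\tfrac12\gamma(\ell-\tau),
\end{equation}
and delete it where $\ell-\tau<-e$. We call the locus $|\ell-\tau|\le e$ the smoothing zone. For small $e$, the zones of different bars are disjoint in $(x,z,\tau)$-space, and the two bars of a switch stay out of their zones there.

Fix a small $\tau_0>0$, and take $e\ll\tau_0$. Then \eqref{eq:shrink} is a front with cusp edges for $\tau_0\le\tau\le\tau_1$, and its first slice is planar isotopic to the given front. The downward speed $\nu$ of a sheet of potential $\mu$ equals $\mu$ outside the zones. Inside them, it lies in $[\mu,\mu+\frac12]$ for the bottom of a bar and in $[\mu-\frac12,\mu]$ for the top. Strands of equal potential outside the zones cross transversely, since they did so originally. It follows that the Legendrian surface is embedded.

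{\bf The sheaf.} Cover the $x$-axis by intervals on which $F$ decomposes as above, overlapping only in pairs and near generic points. Extend each bar by \eqref{eq:shrink}. Extend the block at a switch by keeping its differential. This is allowed, because on a small interval about the switch the differential raises height by more than $\tau_1+e$.

To glue these pieces, we must extend a degree zero morphism between two distinct bars $I,J$. There are two kinds.
\begin{enumerate}
\item The bars have the same potential and $b_I<b_J<t_I<t_J$. The same formula defines a morphism until $\tau=t_I-b_J$, when the bars become disjoint.
\item The potential of $I$ is one more than that of $J$, and $b_J<b_I<t_J<t_I$. The morphism sends the generator at $b_I$ to the one at $t_J$. These move together, so the formula remains valid. It becomes null-homotopic at $\tau=\min(b_I-b_J,\,t_I-t_J)$.
\end{enumerate}
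Both times are smaller than the lengths of $I$ and $J$. So for small $e$ the morphism becomes zero before either bar reaches its smoothing zone, and we extend it by zero. The gluing matrices are triangular with invertible diagonal, so their extensions are isomorphisms.

{\bf Removing a switch.} At time $\tau_1$, near the distinguished switch, the shorter bar survives only as a small triangle with two cusps and one crossing. Remove it by a Reidemeister 1 move, carrying the sheaf along by \cite{GKS}. The crossings created during the shrinking are not switches, since the sheaf is a sum of bars there. So the number of switches has dropped by one. Concatenating the stages gives the movie. It has no closed components, because no component is born as $\tau$ increases.

{\bf The filling.} Make the movie constant near $\tau=0$ and for $\tau\le0$. For small $\sigma>0$ put
\[
Z=r^2z(x,\tau),\qquad \tau=-\sigma\log 2r .
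\]
This is a filling of $F$. If $f>0$ is the difference in $z$ between two sheets, Reeb chords occur where $f_x=0$ and $\sigma f_\tau=2f$. For small $\sigma$ there are none in the parts of the movie which are Legendrian isotopies, since there $f$ is bounded below on the chords of the slices.

In a shrinking part, $f_\tau>0$ says that the lower sheet has the larger speed $\nu$. Hence its potential is at least that of the upper sheet. If it is larger, \eqref{eq:degree} gives $d\ge1$.

Suppose the potentials are equal. Since $f=O(\sigma)$, exactly one of the two sheets is in its smoothing zone. Either the lower sheet is a smoothed bottom, or the upper sheet is a smoothed top. In both cases
\[
f_{xx}=\tfrac12\gamma''\cdot(\ell')^2+O(1).
\]
The unsmoothed strands are near a crossing of the original front, so their slopes differ by a definite amount. As $f_x=0$, the product $(1-\gamma')|\ell'|$ is bounded below. Hence $\gamma''\cdot(\ell')^2$ is at least a constant times $1/e$, and $f_{xx}>0$. So the index is at most one and again $d\ge1$. These bounds persist under a small generic perturbation.

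{\bf Phases.} At a chord with $d\ge2$, the upper phase is larger by \eqref{eq:TY}. At a chord with $d=1$, the phase difference is $\pi-\alpha_1-\alpha_2$, where $\alpha_i\in(0,\pi)$ are the angles between the two tangent planes. Write one Lagrangian sheet as the graph of a differential over the other. By changing the Hessian slowly on a logarithmic scale near the double point, we can make both angles small without creating further double points. This is a Legendrian isotopy, and it makes the filling monotone. \qed

\subsection{Counting chords}

From now on $\Lambda$ is a microlocal unlink. Let $F_i$ be the object with microstalk $k$ on the $i$th component and zero on the others. Then $F=\bigoplus F_i$ has rank one, and $\Hom(F,F)=k^n$.

\begin{lemma}\label{lem:count}
Let $\cX$ be a monotone filling of $F$ with transverse chords and no closed components.
\begin{enumerate}
\item $X$ is a union of $n$ planes, and $\sum(-1)^d=0$, summed over all chords.
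\item If all chords of length less than $a$ have $d\le2$, then $\sum(-1)^d\ge0$, summed over these chords.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $V_c=\Hom(\cX,T_c\cX)$. The crossings at $c>0$ have degree at least one. So for $c>0$ the group $H^1V_c$ injects into $\Hom^1(F,F)=0$, by Lemma \ref{lem:limits}. The crossings at $c<0$ have degree at most one, so $H^2V_{0^-}=0$. The triangle
\[
V_{0^-}\to V_{0^+}\to C^*(X;k)
\]
now gives $H^1(X;k)=0$ and $H^2V_{0^+}=0$. The surface $X$ is graded, hence orientable, so it is a union of $n$ planes. Each chord contributes twice to the Euler characteristic of $\Hom(F,F)$, whence $n=n+2\sum(-1)^d$.

For (2), the cone of $V_{0^+}\to V_{a^-}$ lives in degrees one and two. Its $H^1$ lies between $H^1V_{a^-}=0$ and $H^2V_{0^+}=0$. So its Euler characteristic is nonnegative.
\end{proof}

\section{A barrier}

We now turn the hypothesis on $\Sh_\Lambda$ into a collection of test branes, and choose a phase function adapted to them.

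\subsection{Wrapping}

Fix $\delta>0$ smaller than the length of every Reeb chord of $\Lambda$. The Sato triangle
\[
\Hom(T_\delta F_i,F_j)\to\Hom(F_i,F_j)\to R\Gamma\mhom(F_i,F_j)
\]
has third term $C^*(S^1;k)$ if $i=j$ and zero otherwise. Hence $\Hom(T_\delta F,F_j)=k[-2]$ for every $j$.

There is a second sheaf with this property. On each component choose a strand $z_0(x)$ and a generic point on it, say at $x=0$. For small $a$, consider the front
\[
Z=r^2z_0(x)+r^2a^3\left(-\tfrac12\pm\big(\psi(r)-x^2/a^2\big)^{3/2}\right).
\]
Here $\psi$ is negative for $r\le2$, has one simple zero, and equals $1$ for large $r$. We choose it so that $r^2(\psi^{3/2}-\frac12)$ has exactly one critical point, which is nondegenerate. The constant sheaf on the half-open region between the two sheets is a filling of a small eye sheaf. Its Lagrangian meets $\overline K$ once, transversely. Shift it so that this intersection has degree two.

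Let $\cD_0$ be the sum of these branes over the components, and $P$ the sheaf that it fills. By Lemma \ref{lem:limits} and the crossing formula, $\Hom(P,F_j)=k[-2]$ for every $j$.

By a \emph{wrapping} we mean a nonnegative contact isotopy with compact support in $J^1\bR\setminus\Lambda$.

\begin{lemma}\label{lem:wrap}
There are wrappings $\varphi_1,\varphi_2$ such that the continuation map $T_\delta F\to\varphi_2T_\delta F$ factors through $\varphi_1P$.
\end{lemma}

\begin{proof}
Let $G$ be $P$, or $T_\delta F$, or a wrapping of one of these. Put $QG=\varinjlim\varphi G$, the colimit over all wrappings. By \cite[Theorem 1.2]{Ku}, $Q$ is left adjoint to the inclusion of the sheaves with no singular support in $J^1\bR\setminus\Lambda$.

We claim that $QG\in\Sh_\Lambda$. Off $\Lambda$, the singular support of $QG$ consists of horizontal covectors. On each vertical line, the compactly supported cohomology of every $\varphi G$ vanishes, hence so does that of $QG$. This forces $QG$ to vanish for $z\ll0$. By the involutivity theorem \cite[\S 6.5]{KS}, the set of nonzero horizontal covectors in the singular support is invariant under vertical translation. So it is empty, which proves the claim.

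In $\Sh_\Lambda\cong(\Mod\,k)^n$, the computations of $\Hom(-,F_j)$ above give $QT_\delta F\cong QP$. Moreover
\[
\Hom(QG,QG')=\Hom(G,QG')=\varinjlim\Hom(G,\varphi G').
\]
Indeed, both $QG'$ and a cofinal family of the $\varphi G'$ are microlocally disjoint from $G$. On such sheaves $\Hom(G,-)$ is $R\Gamma(G^\vee\otimes-)$ \cite[Proposition 5.4.14]{KS}, which commutes with colimits. Represent the isomorphism and its inverse by maps $T_\delta F\to\varphi_1P\to\varphi_2T_\delta F$. After further wrapping, their composition is the continuation map.
\end{proof}

\subsection{Test branes}\label{sec:test}

Rescale $x$ so that the supports of these wrappings lie over an arc of $S^1$. Let $\cB$ be a monotone filling of $F$ without closed components, with $B=K$ over $r\ge\frac12$.

A wrapping with Hamiltonian $h$ lifts to the flow of $\chi(r)r^2h$ on $\bR^4$, where $\chi$ vanishes for $r\le1$ and equals $1$ for large $r$. This flow is supported off $\overline B$ and lifts to $J^1\bR^2$. On the end of a filling it induces the cone of the original wrapping and of its continuation map. Write $\Phi_i$ for the lift of $\varphi_i$.

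Choose a function $g(r)$ which equals $\delta r^2$ for $r\le2$ and is affine for large $r$. We require $g'=2rs(r)$ with $0<s\le\delta$ and $|rs'|\le s$. Define three branes
\[
\cB_1=\cB+g,\qquad \cB_2=\Phi_2(\cB+\delta r^2),\qquad \cD=\Phi_1\cD_0 ,
\]
where adding a function means adding it to $Z$. There are continuation maps $\cB\to\cB_1\to\cB_2$. We record three properties.
\begin{enumerate}
\item[(T1)] The map $\cB_1\to\cB_2$ is an isomorphism over $r<1$. Over $r\ge1$, both $\overline B_1$ and $\overline B_2$ are disjoint from $\overline B$.
\item[(T2)] The surface $\overline D$ lies over $r>1$. It meets $\overline B$ in $n$ transverse points of degree two.
\item[(T3)] For some $R_0$, the map $\cB_1\to\cB_2\to T_{R_0}\cB_2$ factors through a vertical translate of $\cD$.
\end{enumerate}
The last holds because, by Lemma \ref{lem:wrap}, the map $\cB_1\to\cB_2$ factors through $\cD$ modulo torsion objects.

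\subsection{The phase function}

\begin{lemma}\label{lem:Theta}
There is a smooth function $\Theta(q,Z)$, nondecreasing in $Z$, with the following properties. We write $\theta_0(q)=\Theta(q,+\infty)$.
\begin{enumerate}
\item $\Theta=\theta_B$ on $B$, and $\partial_Z\Theta=0$ for $|Z|$ large.
\item For $q$ outside a compact subset of $\{r<1\}$, $\Theta$ is independent of $Z$ and homogeneous of degree zero in $q$.
\item Over $r\ge1$ we have $\theta_{B_1}>\theta_0$, $\theta_{B_2}>\theta_0+\pi$ and $\theta_D>\theta_0$, on the respective surfaces.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $r\ge1$, the point of $\overline B_1$ corresponding to $(r,x,y,z)\in\overline K$ is $(r,x,y,z+s(r))$. Its phase is at least $\theta_K-Cs$, because $\operatorname{Hess}g=O(s)$. Choose a homogeneous function on $\bR^4\setminus0$ which equals $\theta_K-(C+1)s$ on $T_s\Lambda$ for $0\le s\le\delta$. This gives the first inequality in (3). The third holds near $\overline D\cap\overline K$, by (T2) and \eqref{eq:TY}.

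The rest of $\overline D$, and the part of $\overline B_2$ over $r\ge1$, have bounded phases and stay at a positive angle from $\overline K$. So all of (3) holds after subtracting a large multiple of a nonnegative homogeneous function which vanishes exactly on $\overline K$.

Over a neighborhood of any point of $\overline B$ we can extend $\theta_B$ to a function which is nondecreasing in $Z$ and independent of $Z$ for $|Z|$ large. At a double point this uses monotonicity. Patch these extensions to the homogeneous function by a partition of unity in $q$.
\end{proof}

\section{The phase equation}

In this section we set up the deformation of $B$ and show that it develops no singularities.

\subsection{Holomorphic curves}

Let $\Omega$ be the standard complex volume form on $\bR^4$. For $\vartheta\in\bR$, let $J_\vartheta$ be the orthogonal complex structure with K\"ahler form $\operatorname{Re}(e^{-i\vartheta}\Omega)$. Its complex lines are exactly the oriented Lagrangian planes of phase $\vartheta$. We orient $\bR^4$ by these structures. Two transverse planes of equal phase meet positively and have $d=1$. Since the sign depends only on the parity of $d$, a double point has sign $-(-1)^d$.

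If $\vartheta$ is a function on $J^1\bR^2$, lift $J_\vartheta$ to the contact distribution $\xi$. Extend it to $J^1\bR^2\times\bR=\bR^6$ by sending $\partial_Z$ to the new direction. A Legendrian surface with $\theta_L=\vartheta|_L$ is then a holomorphic curve in $J^1\bR^2\times\{0\}$. If $\vartheta$ does not depend on $Z$, then $\overline L$ is a holomorphic curve in $\bR^4$.

\subsection{The boundary value problem}

Let $\rho$ be large, and write $K[a,b]$ for the part of $\overline K$ with $a\rho\le|q|\le b\rho$. This is a $J_{\theta_0}$-holomorphic curve. Foliate a thin tube around $K[0.1,1.1]$ by transverse $J_{\theta_0}$-holomorphic disks, as in \cite[\S 5]{Ta}. We do this once for the homogeneous structure at unit scale and then dilate by $\rho$. We take the tube disjoint from $\overline B_2$ and $\overline D$.

The disks are Lagrangian. So the tube is a neighborhood of the zero section in $T^*\overline K$, with these disks as fibers, and its preimage in $J^1\bR^2$ lies in $J^1\overline K$. The $1$-jet of a function $f$ has phase $\theta_0$ precisely when $f$ solves an elliptic equation
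\begin{equation}\label{eq:quasi}
a^{ij}(\cdot,df)f_{ij}=b(\cdot,df),\qquad b(\cdot,0)=0 .
\end{equation}
There is no determinant term because the fibers are holomorphic. Norms of $f$ are measured after dilating by $1/\rho$. Fix $\epsilon_0>0$, small compared with the width of the tube.

\begin{definition}
A \emph{solution} for $\vartheta$ is an embedded Legendrian union $L$ of $n$ closed disks with $\theta_L=\vartheta|_L$, of the following form. It is the union of a compact piece $L_{in}$ and the $1$-jet of a function $f$ on $K[\frac12,1]$ which vanishes on the outer boundary, and
\[
\|f\|_{C^3}\le\epsilon_0,\qquad |q|\le0.6\rho\ \text{ on }L_{in}.
\]
It is \emph{strict} if both inequalities are strict. We write $\widehat L$ for the surface obtained by cutting $f$ off to zero on the collar $\rho-1\le|q|\le\rho$ and continuing by $K$.
\end{definition}

Let $\zeta(Z)=\pi/2+\arctan Z$. For $\epsilon,t\ge0$ put
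\[
\vartheta_{\epsilon,t}(q,Z)=\Theta(q,Z+t)+\epsilon\,\zeta(Z+t).
\]
The truncation of $B$ is a strict solution for $\vartheta_{0,0}$, by Lemma \ref{lem:count}.

For a family of solutions, let $c$ be the value of the contact form on the velocity. The normal velocity of $\overline L$ is $i\nabla c$, and it changes the phase by $\Delta c$. So
\begin{equation}\label{eq:lin}
\Delta c+\langle v,\nabla c\rangle-(\partial_Z\vartheta)\,c=\dot\vartheta,\qquad c|_{\partial L}=0 ,
\end{equation}
where $|v|$ is bounded in terms of $\rho$ and $d\vartheta$. Since $\partial_Z\vartheta\ge0$, the operator is invertible. Hence strict solutions persist, uniquely, under small changes of $\vartheta$.

We first increase $\epsilon$ slightly from zero. Then we keep $\epsilon$ fixed and increase $t$, obtaining solutions $L_{\epsilon,t}$ for as long as they remain strict. By the maximum principle $c\le0$ throughout. In the second stage $\dot\vartheta=\partial_Z\vartheta$, so $c+1$ solves the homogeneous equation, and
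\begin{equation}\label{eq:speed}
-1\le c\le0 .
\end{equation}

Thus $\widehat L_{\epsilon,t}$ is obtained from $B$ by a compactly supported nonpositive isotopy. It carries a filling $\cL$ of $F$, with a continuation map $\iota:\cL\to\cB$. This filling is monotone, because $\partial_Z\vartheta>0$ and the collar contains no ends of chords.

\subsection{Compactness}

\begin{lemma}\label{lem:area}
For fixed $\rho$ and $T$, the area of $L_{\epsilon,t}$ is bounded for $t\le T$, uniformly in small $\epsilon$.
\end{lemma}

\begin{proof}
Multiply \eqref{eq:lin} by $c$ and integrate. By \eqref{eq:speed} and the bound on $v$, we get $\int|\nabla c|^2\le C\operatorname{Area}$. The mean curvature of $\overline L$ is $i\nabla\theta_L$. It is bounded, since $\theta_L=\vartheta|_L$ and $dZ=\lambda$ on $L$. On $\partial L$, the gradient of $c$ is bounded by the Schauder estimates on the graphical part. The first variation formula gives
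\[
\frac{d}{dt}\operatorname{Area}\le C\int|\nabla c|+C\le C'(\operatorname{Area}+1).\qedhere
\]
\end{proof}

By the monotonicity formula the diameters are bounded too. Gromov compactness needs only bounds on area and genus, and no taming form \cite{Fi}. So a sequence of these solutions has a subsequence converging to $n$ holomorphic disks with trees of spheres attached, all tangent to $\xi$.

\begin{lemma}\label{lem:sphere}
If $\partial_Z\vartheta>0$ everywhere, there is no nonconstant holomorphic sphere in $J^1\bR^2$ tangent to $\xi$.
\end{lemma}

\begin{proof}
We may take the sphere to be simple, so that it is an embedding away from finitely many points. On a small disk about each of these points, the equation for the projection $u$ to $\bR^4$ reads $\bar\partial u=A(u,Z)\overline{\partial u}$. Here $A$ is small, and $Z$ is obtained by integrating $u^*\lambda$ along rays from the center. Any solution is Lagrangian, so that $Z$ is a primitive of $u^*\lambda$.

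By the implicit function theorem, the nearby solutions are parametrized by holomorphic maps. In particular we may add to $u$, approximately, any small affine map. By Sard's theorem, a generic choice makes the projections of all these disks immersed, with transverse double points. Patch them to the old sphere along annuli where it is embedded.

The result is an immersed Legendrian sphere. Its short chords have both ends on the new disks, and its other chords are close to chords of the old sphere. In either case the upper phase is the larger. At a self-intersection the two sheets have equal phases and transverse projections, so separating them creates a chord with $d=1$.

After a generic perturbation we have an embedded Legendrian sphere whose chords all have grading $1-d\le0$ in Legendrian contact homology. As there are no chords of grading one, its algebra has an augmentation. But for a closed connected Legendrian surface in $\bR^5$, the linearized homology of any augmentation over $\mathbb Z/2$ is nonzero in grading two \cite[Theorem 5.5]{EES}. This is a contradiction.
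\end{proof}

\begin{proposition}\label{prop:closed}
Let $\epsilon>0$. If $L_{\epsilon,t}$ exists for $t<t_0$, then it converges smoothly to a solution, possibly not strict, as $t\to t_0$.
\end{proposition}

\begin{proof}
By the two lemmas, a subsequence converges smoothly to a holomorphic map $u$ from $n$ disks. It is injective near the boundary, so it is an embedding away from finitely many interior points. It suffices to show that there are no such points. The invertibility of \eqref{eq:lin} then gives convergence of the whole family.

Suppose $w$ is a singular point of the image. By the theorem of Micallef and White \cite{MW}, \cite[Appendix E]{MS}, there is a $C^1$ chart of $\bR^6$ at $w$, with complex linear derivative at $w$, in which the image is a complex curve germ. The limits of secant lines of such a germ form a complex cone. Our curve lies in a real hyperplane, so this cone lies in the largest complex subspace of that hyperplane, which is $\xi_w$.

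This has two consequences. First, the projection to $\bR^4$ is injective on the germ. So there is an $a>0$ such that the limit has no chords with length in $(0,2a)$. Second, the straight homotopy from this projection to the complex linear projection onto $\xi_w$ in the chart is injective on the germ, and its derivative stays nearly complex linear. The linear projection gives a reduced singular plane curve germ, whose delta invariant $\delta_w$ is positive. By the local adjunction formula \cite[Appendix E]{MS}, the nearby immersed surfaces, whose tangent planes are nearly complex, have $\delta_w$ double points coming from a neighborhood of $w$, counted with sign.

Thus for $t$ in the subsequence near $t_0$, and after a small generic perturbation, the chords of length less than $a$ satisfy $\sum(-1)^d=-\sum_w\delta_w<0$. Their phase differences are close to zero, so they have $d\le2$. This contradicts Lemma \ref{lem:count}(2).
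\end{proof}

\section{Estimates from sheaves}

It remains to control where the solutions go. Throughout this section $L=L_{\epsilon,t}$, with $t$ arbitrary and $\epsilon$ small depending on $\rho$. We first show that $\cL$ stays close to $\cB$ as a sheaf, and then convert this into geometric bounds.

\begin{proposition}\label{prop:interleave}
There is a constant $C$, independent of $\rho$, $\epsilon$ and $t$, such that $\mathsf t^R:\cL\to T_R\cL$ factors through $\cB$ for all $R\ge C\rho$.
\end{proposition}

\begin{proof}
Let $\cC$ be the cone of $\iota:\cL\to\cB$. It has compact support, lying over $r\le2\rho$. Let $\cA$ be the fiber of $\cB_1\to\cB_2$. By (T1), its microsupport lies in $B_1\cup B_2$, over $r\ge1$. After a small negative perturbation of $\widehat L$, we may assume that all intersections of projections below are transverse. We claim that
\begin{equation}\label{eq:vanish}
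\Hom^0(\cD,T_c\cC)=0\ \text{ for all }c,\qquad \Hom^0(\cA,T_c\cC)=0\ \text{ for }c\ge C_1\rho .
\end{equation}

Off the collar we have $\theta_L\le\theta_0+\pi\epsilon$. By Lemma \ref{lem:Theta}(3) and \eqref{eq:TY}, the points over $r\ge1$ where $D$ or $B_1$ meets $T_c\widehat L$ have degree at least one. Those where $B_2$ meets it have degree at least two. The collar projects into the tube, so its translates miss $D$ and $B_2$. They meet $B_1$ only for $|c|<C_1\rho$, because in the coordinates of $J^1\overline K$ both have height $O(\rho)$ there. This is where we use that $g$ grows linearly.

So in the stated ranges, $\mhom(\cD,T_c\cL)$ and $\mhom(\cA,T_c\cL)$ live in degrees at least one. By (T1) and (T2), the same is true with $\cB$ in place of $\cL$. Hence $\mhom(\cD,T_c\cC)$ and $\mhom(\cA,T_c\cC)$ live in nonnegative degrees. By \S\ref{sec:cross}, the groups in \eqref{eq:vanish} inject into those for larger $c$. Since $\cC$ is torsion, they vanish.

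Now take $c=O(\rho)$ larger than both $C_1\rho$ and $g(3\rho)$. Over $r<3\rho$ there is a continuation map $\cB_1\to T_c\cB$. Composing with $\cB\to\cC$ gives a global morphism $\pi:\cB_1\to T_c\cC$. By the second vanishing, $\pi$ extends to $\cB_2$. By (T3), $\mathsf t^{R_0}\pi$ then factors through a translate of $\cD$. By the first vanishing, it is zero.

Precomposing with $\cB\to\cB_1$, we see that $\cB\to T_R\cC$ is zero for $R\ge c+R_0$. So there is a map $j:\cB\to T_R\cL$ with $\iota j=\mathsf t^R$. The difference $j\iota-\mathsf t^R$ is killed by $\iota$, whose cone is torsion, so it is killed by some $\mathsf t^{c'}$. By monotonicity and Lemma \ref{lem:inj}, it is zero.
\end{proof}

On its own this would allow $L$ to have long thin folds far from $B$. The next lemma uses the phase to exclude them.

\begin{lemma}\label{lem:far}
Suppose that $\mathsf t^R:\cL\to T_R\cL$ factors through $\cB$, and that $R$ is not the length of a chord of $\widehat L$. Let $\chi:J^1\bR^2\to[0,1]$ have support bounded in $q$ and disjoint from $T_{-s}B$ for $0\le s\le R$. Let $\psi_a$ be the time $R$ contact flow of $1-a\chi$. Assume that
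\[
\theta_{\widehat L}-\theta_{\psi_a\widehat L}>-\pi\quad\text{on }\widehat L\cap\psi_a\widehat L,\ \text{ for }0\le a\le1 .
\]
Then $\chi$ is not identically $1$ near any point of $\widehat L$.
\end{lemma}

\begin{proof}
Suppose $\chi=1$ near $w\in\widehat L$. As $a$ decreases, $\psi_a$ is a nonnegative isotopy ending at $\psi_0=T_R$. It is stationary near $B$, so $\Hom(\cB,\psi_a\cL)$ does not depend on $a$. Hence $\mathsf t^R$ factors through $\psi_a\cL$ for every $a\ge0$.

Since $1-\chi\ge0$, there is also a continuation map $m:\cL\to\psi_1\cL$, and its image in $\Hom^0(\cL,T_R\cL)$ is $\mathsf t^R$. By Lemma \ref{lem:inj}, it is the only element of $\Hom^0(\cL,\psi_1\cL)$ with this image. So $m$ factors through $\psi_a\cL$ for $a>1$.

Now $m$ is a microlocal isomorphism at $w$, because $1-\chi$ vanishes near $w$. But for $a$ slightly larger than $1$, the surface $\psi_a\widehat L$ agrees near $w$ with $T_{(1-a)R}\widehat L$, which does not contain $w$. This is a contradiction.
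\end{proof}

\begin{proposition}\label{prop:confine}
Given $\eta>0$, for all large $\rho$ there is an $N$ such that, for all small $\epsilon$ and all $t$:
\begin{enumerate}
\item the part of $\overline L$ with $0.2\rho\le|q|\le0.7\rho$ lies within $\eta\rho$ of $\overline K$;
\item $Z\ge-3N$ on $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:far} with a generic $R\in[C\rho,C\rho+1]$.

(1) Suppose a point violates the claim. Take $\chi=\chi(q)$ to be a bump function on the ball of radius $\eta\rho/2$ about it. Then $\psi_a$ covers a Hamiltonian flow which moves points by $O(R/\eta\rho)$, and whose derivative differs from the identity by $O(R/\eta^2\rho^2)$. In this region $\theta_L$ is within $\pi\epsilon$ of $\theta_0$, whose gradient is $O(1/\rho)$. So the phase differences in the lemma are $O(\epsilon+1/\eta^2\rho)$. For large $\rho$ the lemma applies and gives a contradiction.

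(2) Take $\chi=\chi_1(Z/N)\chi_2(q)$. Here $\chi_1$ equals $1$ below $-2$ and vanishes above $-1$, and $\chi_2$ equals $1$ for $|q|\le2\rho$ and vanishes for $|q|\ge3\rho$. If $N\gg\rho^2$, the support is far from $B$ and from the collar.

Along trajectories starting on $L$, the flow fixes the base point and multiplies the fiber coordinate by $1+O(R/N)$. For $a\le1$ it does not decrease $Z$. Its derivative on $\xi$ tends to the identity as $N\to\infty$. The function $\vartheta_{\epsilon,t}$ is nondecreasing in $Z$, and Lipschitz in $q$ uniformly in $t$. So the phase differences in the lemma are bounded below by a quantity which tends to zero as $N\to\infty$, uniformly in $\epsilon$ and $t$. For large $N$ the lemma shows that $L$ has no point with $Z<-2N$.
\end{proof}

\section{Existence and uniqueness}\label{sec:end}

We now assemble the proofs. The constants are chosen in the order $\epsilon_0$, $\eta$, $\rho$, $N$, $T$, $\epsilon$.

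\begin{proposition}\label{prop:final}
For large $\rho$ there is a strict solution for $\theta_0$ whose projection to $\bR^4$ is embedded.
\end{proposition}

\begin{proof}
Choose $T$ so large that $\Theta(q,Z+T)=\theta_0(q)$ for $Z\ge-3N$. By Proposition \ref{prop:closed}, the path $L_{\epsilon,t}$ continues up to and including a time $t_\epsilon\le T$, at which either $t_\epsilon=T$ or the solution is not strict. Take a Gromov limit of $L_{\epsilon,t_\epsilon}$ along a sequence $\epsilon\to0$.

{\bf The path reaches $T$.} For $|q|\ge0.2\rho$, the limit projects to a $J_{\theta_0}$-holomorphic curve. By Proposition \ref{prop:confine}(1), with $\eta$ small, it lies well inside the tube. So its intersection number with the fibers over $K[0.3,0.65]$ is locally constant. This number is one at $|q|=0.65\rho$, where only the graphical part is present. By positivity of intersections, each fiber meets the curve once and transversely. Thus the function $f$ of the limit extends to a solution of \eqref{eq:quasi} on $K[0.3,1]$, the curve has no other part over this region, and the convergence is smooth there. In particular $|q|<0.55\rho$ on the limit of $L_{in}$.

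After dilating by $1/\rho$, we have $|df|=O(\eta)$ on $K[0.3,0.65]$. The interior $C^{1,\alpha}$ estimate in two variables \cite[Theorem 12.4]{GT} and the bound $\|f\|_{C^3}\le\epsilon_0$ on $K[\frac12,1]$ give a H\"older bound for $df$ on $K[0.4,1]$. So $f$ solves there a linear uniformly elliptic equation with controlled H\"older coefficients and no zeroth order term.

On each component, $f$ is within $O(\eta)$ of a constant $m$ on $K[0.4,0.65]$, and it vanishes on the outer boundary. By the strong maximum principle, $|f|\le(1-\kappa)(|m|+O(\eta))$ at $|q|=0.6\rho$, for some $\kappa>0$ independent of $\eta$ and $\rho$. Hence $m=O(\eta)$. The maximum principle and the Schauder estimates give $\|f\|_{C^3}=O(\eta)$ on $K[\frac12,1]$.

So if $\eta$ was chosen small compared with $\epsilon_0$, then $L_{\epsilon,t_\epsilon}$ is strict for small $\epsilon$ in the sequence. Therefore $t_\epsilon=T$.

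{\bf The limit is embedded.} By Proposition \ref{prop:confine}(2) and the choice of $T$, the whole limit projects to a $J_{\theta_0}$-holomorphic curve in $\bR^4$. If it had nonconstant spheres, one of them would meet one of the disks. Their intersection number would be positive. But it is zero, because the sphere is null-homologous and the disk extends to a proper plane with no further intersections with it.

So the convergence is smooth. The limit disks are simple, and the sum of the delta invariants of their singular points is the signed number of double points of $\overline L_{\epsilon,T}$. This is zero by Lemma \ref{lem:count}(1). Hence the disks are embedded and disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L$ be the solution of Proposition \ref{prop:final}. The projection of $\widehat L$ is an embedded exact Lagrangian union of $n$ planes, which agrees with the cone on $\Lambda$ outside a compact set.
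\end{proof}

\begin{lemma}\label{lem:one}
For given $\theta_0$ and $\rho$, there is at most one solution with embedded projection.
\end{lemma}

\begin{proof}
Let $E\ne E'$ be the disks of two such solutions which bound the same component of $\Lambda$. On the graphical annulus, $u=f-f'$ solves a linear elliptic equation with no zeroth order term and vanishes on the outer boundary. It is not identically zero, by unique continuation.

So $du$ satisfies an equation of Cauchy-Riemann type, with the totally real boundary condition that it be conormal. By the similarity principle its zeros are isolated and of positive order, including on the boundary. Along a circle just inside the boundary, $du$ therefore has winding number $w\ge0$ relative to the conormal direction, where $w$ is half the total order of the boundary zeros.

Truncate both disks at this circle. Their intersection number depends only on the boundary framing, and their complex normal bundle is the canonical bundle. So it equals $-(1+w)<0$. This contradicts positivity of intersections.
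\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
An orientable exact filling has Euler characteristic $-tb(\Lambda)$ \cite{Ch}, which is $n$ by Theorem \ref{thm:main}. It has no closed components, so it is a union of $n$ disks.

Let $B^1,B^2$ be the Legendrian lifts of two such fillings. After a common dilation, they agree with $K$ over $r\ge\frac12$. They have no Reeb chords, so they carry rank one sheaves which vanish for $Z\ll0$ \cite{Gu,JT,L2}. After adjusting the gradings of the components, these are fillings of $F$, by the hypothesis on $\Sh_\Lambda$. They are trivially monotone.

Over $r\ge1$, the test surfaces of \S\ref{sec:test} are the same for both. Choose functions $\theta^1,\theta^2$ on $\bR^4$ which extend the phases of the two fillings, and which agree with the homogeneous function of Lemma \ref{lem:Theta} outside a compact subset of $\{r<1\}$. Choose $\theta^+\ge\theta^1,\theta^2$ with the same behavior outside such a set.

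Let $\beta(Z)$ be nondecreasing, zero on the heights of the $B^i$ over $r\le1$, and equal to one for large $Z$. For $0\le s\le1$, the function
\[
\Theta=\theta^i+s\beta(Z)(\theta^+-\theta^i)
\]
has the properties in Lemma \ref{lem:Theta} for $B=B^i$. The size of $\rho$ needed in Proposition \ref{prop:final} does not depend on $s$. So for a single $\rho$ we obtain strict solutions with embedded projection for all the functions $(1-s)\theta^i+s\theta^+$.

By Lemma \ref{lem:one} and the invertibility of \eqref{eq:lin}, these solutions depend smoothly on $s$. At $s=0$ the solution is the truncation of $B^i$. At $s=1$ it is the same for $i=1$ and $i=2$. After cutting off, we have a compactly supported isotopy of embedded exact Lagrangians from one filling to the other, with primitives fixed at infinity. Such an isotopy is Hamiltonian.
\end{proof}

\begin{thebibliography}{NRSSZ}

\bibitem[AE]{AE} J. Asplund and T. Ekholm, \emph{Chekanov-Eliashberg dg-algebras for singular Legendrians}, J. Symplectic Geom. 20 (2022).

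\bibitem[Be]{Be} C. Bellettini, \emph{Almost complex structures and calibrated integral cycles in contact 5-manifolds}, arXiv:0912.3640.

\bibitem[BZ]{BZ} J. Breen and A. Zupan, \emph{Convex ribbon disks, quasipositivity, and Lagrangian sliceness}, arXiv:2611.05331.

\bibitem[Ch]{Ch} B. Chantraine, \emph{Lagrangian concordance of Legendrian knots}, Algebr. Geom. Topol. 10 (2010).

\bibitem[ChP]{ChP} Yu. Chekanov and P. Pushkar', \emph{Combinatorics of fronts of Legendrian links and the Arnol'd 4-conjectures}, Russian Math. Surveys 60 (2005).

\bibitem[CNS]{CNS} C. Cornwell, L. Ng and S. Sivek, \emph{Obstructions to Lagrangian concordance}, Algebr. Geom. Topol. 16 (2016).

\bibitem[EES]{EES} T. Ekholm, J. Etnyre and J. Sabloff, \emph{A duality exact sequence for Legendrian contact homology}, Duke Math. J. 150 (2009).

\bibitem[EHK]{EHK} T. Ekholm, K. Honda and T. K\'alm\'an, \emph{Legendrian knots and exact Lagrangian cobordisms}, arXiv:1212.1519.

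\bibitem[EL]{EL} T. Ekholm and Y. Lekili, \emph{Duality between Lagrangian and Legendrian invariants}, arXiv:1701.01284.

\bibitem[EP]{EP} Y. Eliashberg and L. Polterovich, \emph{Local Lagrangian 2-knots are trivial}, Ann. of Math. 144 (1996).

\bibitem[EN]{EN} J. Etnyre and L. Ng, \emph{Legendrian contact homology in $\bR^3$}, arXiv:1811.10966.

\bibitem[Fi]{Fi} J. Fish, \emph{Target-local Gromov compactness}, Geom. Topol. 15 (2011).

\bibitem[FQ]{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[GPS]{GPS} S. Ganatra, J. Pardon and V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, arXiv:1809.08807.

\bibitem[GR]{GR} H. Gao and D. Rutherford, \emph{Non-fillable augmentations of twist knots}, Int. Math. Res. Not. (2023).

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

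\bibitem[Gu]{Gu} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).

\bibitem[GKS]{GKS} S. Guillermou, M. Kashiwara and P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).

\bibitem[GS]{GS} S. Guillermou and P. Schapira, \emph{Microlocal theory of sheaves and Tamarkin's non displaceability theorem}, in Homological mirror symmetry and tropical geometry, Springer, 2014.

\bibitem[JT]{JT} X. Jin and D. Treumann, \emph{Brane structures in microlocal sheaf theory}, J. Topol. 17 (2024).

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[Ku]{Ku} C. Kuo, \emph{Wrapped sheaves}, arXiv:2102.06791.

\bibitem[KL]{KL} C. Kuo and W. Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.

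\bibitem[L1]{L1} W. Li, \emph{Estimating Reeb chords using microlocal sheaf theory}, arXiv:2106.04079.

\bibitem[L2]{L2} W. Li, \emph{Lagrangian cobordism functor in microlocal sheaf theory II}, arXiv:2308.05089.

\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., American Mathematical Society, 2012.

\bibitem[MW]{MW} M. Micallef and B. White, \emph{The structure of branch points in minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. 141 (1995).

\bibitem[NRSSZ]{NRSSZ} L. Ng, D. Rutherford, V. Shende, S. Sivek and E. Zaslow, \emph{Augmentations are sheaves}, Geom. Topol. 24 (2020).

\bibitem[PR]{PR} Y. Pan and D. Rutherford, \emph{Augmentations and immersed Lagrangian fillings}, J. Topol. 16 (2023).

\bibitem[STZ]{STZ} V. Shende, D. Treumann and E. Zaslow, \emph{Legendrian knots and constructible sheaves}, Invent. Math. 207 (2017).

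\bibitem[Ta]{Ta} C. Taubes, \emph{$SW\Rightarrow Gr$: from the Seiberg-Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996).

\bibitem[TY]{TY} R. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. 10 (2002).

\end{thebibliography}

\end{document}
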